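\documentclass{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Time-periodic flow past a moving impurity in the Gross-Pitaevskii model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Gross-Pitaevskii equation, critical velocity, limit cycle, gray solitons, Weyl function}
\subjclass{Primary: 35Q55, 35B10, 35B40. Secondary: 37K15.}

\begin{document}
\begin{abstract}
We study the one-dimensional Gross-Pitaevskii equation with a repulsive delta impurity moving at velocity $v$. Stationary flows exist only up to a critical velocity $v_c$, and simulations going back to Hakim indicate that faster flows become periodic in time and shed gray solitons. We prove this for strong impurities, for all velocities up to any fixed value below twice the speed of sound, and for localized initial data that need not be small. If $|v|\le v_c$, the solution converges locally to a stationary flow. If $|v|>v_c$, it converges locally to a time-periodic solution which does not depend on the data, and the convergence is exponential at the impurity. The period is asymptotic to $\pi/\sqrt{v^2-v_c^2}$, and on average at least one gray soliton is created downstream in each period. The proof uses the analytic continuation of the Weyl functions of the two half-lines to turn the conservative equation into a dissipative system at the impurity.
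\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the long-time behavior of the Gross-Pitaevskii equation on the line, with a repulsive point impurity of strength $g>0$ that travels at velocity $v$. In the frame of the impurity, and in the normalization of Antonelli and Caliaro \cite{AC}, the equation is
\begin{equation}\tag{GP-$\delta$}\label{GP}
i\partial_tu-\tfrac12\partial_x^2u+iv\partial_xu-(1-|u|^2)u+g\delta(x)u=0,\qquad |u|\to1\ \text{ as }|x|\to\infty .
\end{equation}
It models a Bose-Einstein condensate streaming past an obstacle. The speed of sound is $1$, and for $v>0$ the half-line $x>0$ lies downstream.

Time-independent solutions, which we call \emph{stationary flows}, describe frictionless motion. Hakim \cite{H} and Mari\c s \cite{M} showed that they exist exactly when $|v|\le v_c(g)$, for an explicit $v_c(g)\in(0,1)$ with $v_c(g)\sim1/(2g)$ as $g\to\infty$. They consist of two pieces of a dark soliton, so that $|u|\le1$, and they form two branches which merge at $v_c$. Antonelli and Caliaro proved that one branch is orbitally stable (see \cite[Section 1.3]{AC}). In \cite{AC} they proved spectral instability of flows on the other branch for weak smooth potentials, and extended the result formally to a weak delta. Existence and nonexistence for general measure potentials are studied in \cite{M,ALM}.

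These results do not describe what happens once superfluidity is lost. In Hakim's simulations the flow above $v_c$ emits gray solitons repeatedly. The periodic regime was studied further by numerical and formal methods in \cite{P,LEGK}, and Pham and Brachet \cite{PB} found a period of order $(v-v_c)^{-1/2}$. This picture is part of the formal superfluidity criterion recalled in \cite{ALM}. To our knowledge, it has not been proved for any impurity that the periodic regime exists, or that solutions approach it. The equation is autonomous and Hamiltonian, so the period must be selected by the dynamics, and any attraction must come from radiation.

Our goal is to prove both statements for strong impurities.

\subsection{Existence and attractivity of the periodic flow}
For $R\ge2$, let $X_R$ be the set of $u_0\in H^1_{loc}(\R)$ that are equal to constants of modulus one on $(-\infty,-R]$ and on $[R,\infty)$, and satisfy
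\[
\int_\R|u_0'|^2dx+g|u_0(0)|^2\le R .
\]
We denote by $u$ the global solution with datum $u_0$ (Lemma \ref{cauchy}).

\begin{theorem}\label{main}
Let $R\ge2$ and $1\le v_0<2$. There are $g_0,\gamma>0$ such that the following holds for $g\ge g_0$ and $|v|\le v_0$.
\begin{enumerate}
\item[(a)] Let $|v|\le v_c(g)$. For every $u_0\in X_R$ there are a stationary flow $\phi$ and a real function $\alpha(t)$ such that $e^{-i\alpha(t)}u(\cdot,t)\to\phi$ locally uniformly as $t\to+\infty$.
\item[(b)] Let $|v|>v_c(g)$. There are $T>0$, $\omega\in\R$ and a continuous distributional solution $U$ of the equation in \eqref{GP} on $\R^2$, depending only on $g$ and $v$, such that
\[
U(x,t+T)=e^{i\omega}U(x,t),\qquad \sup_{y\in\R}\int_0^T\!\!\int_y^{y+1}\bigl(|\partial_xU|^2+|U|^4\bigr)dx\,dt<\infty .
\]
No smaller $T>0$ satisfies the first relation, whatever $\omega$. For every $u_0\in X_R$ there are $\alpha,\tau_0\in\R$ such that
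\[
u(\cdot,t)-e^{i\alpha}U(\cdot,t+\tau_0)\to0\quad\text{locally uniformly as }t\to+\infty .
\]
This difference and its two one-sided $x$-derivatives are $O(e^{-\gamma t})$ at $x=0$.
\item[(c)] Uniformly for $v_c(g)<|v|\le v_0$,
\begin{gather*}
T=\frac{\pi}{\sqrt{v^2-v_c(g)^2}}\bigl(1+O(g^{-1})\bigr),\\
2g|U(0,t)|=\bigl|(1-\tfrac v2)^2e^{i\Psi(t)}+(1+\tfrac v2)^2\bigr|+O(g^{-1/2}),
\end{gather*}
where $\Psi$ is increasing and $\Psi(t+T)=\Psi(t)+2\pi$.
\end{enumerate}
\end{theorem}

Thus $U$ is a limit cycle modulo the gauge symmetry, and $v_c$ is the exact threshold between stationary and periodic behavior. The density at the impurity and the drag force, which are quadratic in the boundary values, converge exponentially to periodic functions. The condition at infinity in \eqref{GP} is not claimed for $U$, which is a local limit and contains the emitted waves.

The function $\Psi$ is a phase difference across the impurity. To leading order it obeys $\Psi'=2(v-v_c\sin\Psi)$ for $v>0$, the classical equation of an overdamped Josephson junction. See \cite{PCS} for the sinusoidal current-phase relation of a strong barrier.

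\subsection{Emission of gray solitons}
Set $\mu=1+v^2/2$. The function $q=e^{ivx-i\mu t}\bar u$ solves
\begin{equation}\label{NLS}
iq_t+\tfrac12q_{xx}-|q|^2q=g\delta(x)q .
\end{equation}
Gray solitons correspond to eigenvalues of the Zakharov-Shabat operator \cite{ZS}
\[
L(t)=\begin{pmatrix}i\partial_x&-iq\\ i\bar q&-i\partial_x\end{pmatrix}
\]
in the spectral gap $(-1-\frac v2,1-\frac v2)$. We let $L(t)$ act on the half-line $x>0$, with the two components equal at $x=0$.

\begin{theorem}\label{sol}
Let $g\ge g_0$, $v_c(g)<v\le v_0$ and $u_0\in X_R$. For all large $t$, the operator $L(t)$ has at least $t/T$ eigenvalues in the gap.
\end{theorem}

\begin{remark}
The threshold $g_0$ depends on $R$ and $v_0$. Weak and moderate impurities, extended potentials and general finite-energy data remain open. The bound $v_0<2$ is natural, since at $v=2$ the density $(1-v/2)^2$ behind an impenetrable wall vanishes.
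\end{remark}

\subsection{The method}
The impurity destroys integrability, but \eqref{NLS} has a Lax pair on each half-line. The two Weyl functions evolve by Riccati equations driven by the boundary values. This is the setting of \cite{S2} and of the unified transform \cite{F}, from which we take the idea of comparing the spectral parameters $k$ and $-k$. Contour formulas for the Dirichlet-to-Neumann map appear in \cite{BFS}. Time-periodic boundary values are studied in \cite{L,LF}, where the periodicity is prescribed or assumed.

Our main point is that each Weyl function continues to a sector containing a half-plane, and that the Riccati flow is exponentially damped near the edges of this sector. Section \ref{spec} constructs the continuation. Section \ref{trans} shows that large data relax to a pair of half black solitons, up to a small error. Section \ref{pert} shows that afterwards the state is determined by one relative phase, up to exponentially small terms. Sections \ref{stat}--\ref{emis} analyze this phase and return to the solution.

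\section{The spectral problem}\label{spec}
We fix $R$ and $v_0$, and put $\eps=1/(2g)$. Constants $C,c>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $R$ and $v_0$ unless we say otherwise.

\subsection{Reduction to two half-lines}
For $x\ge0$ let $q_\pm(x,t)=q(\pm x,t)$, and set $f(t)=q(0,t)$ and $h_\pm(t)=\partial_xq_\pm(0,t)$. The following standard facts are proved in Appendix \ref{app}.

\begin{lemma}\label{cauchy}
For $g\ge1$, $|v|\le v_0$ and $u_0\in X_R$ there is a unique solution $u\in u_0+C(\R;H^1)$. For every $t_1>0$,
\[
\sup_{|t|\le t_1}\bigl(\|q(t)\|_{L^\infty}+g^{1/2}|f(t)|\bigr)+\sup_{x\ge0}\|\partial_xq_\pm(x,\cdot)\|_{L^2(-t_1,t_1)}\le C(t_1).
\]
Moreover,
\begin{equation}\label{jump}
f=\eps(h_++h_-).
\end{equation}
\end{lemma}

When we treat one half-line we drop the sign $\pm$ and write
\[
\nu=\pm v,\qquad a=-1-\nu/2,\qquad b=1-\nu/2 .
\]
Thus $b_\pm=1\mp v/2$. Both $b$ and $-a$ are at least $1-v_0/2$, and $q(x,0)$ is a unimodular multiple of $e^{i\nu x}$ for $x\ge R$.

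\subsection{Weyl functions}
On $x>0$, equation \eqref{NLS} is the compatibility condition of the systems
\begin{equation}\label{lax}
\Phi_x=\begin{pmatrix}-ik&q\\ \bar q&ik\end{pmatrix}\Phi,\qquad
\Phi_t=\begin{pmatrix}-i(k^2+\frac12|q|^2)&kq+\frac i2q_x\\ k\bar q-\frac i2\bar q_x&i(k^2+\frac12|q|^2)\end{pmatrix}\Phi
\end{equation}
for $\Phi=(\varphi_1,\varphi_2)^T$. The quantity $N=|\varphi_2|^2-|\varphi_1|^2$ satisfies
\begin{equation}\label{Nx}
N_x=-2\Im k\,|\Phi|^2 .
\end{equation}
For $\Im k>0$ and continuous $q$, the first system has a unique solution in $L^2(0,\infty)$ up to a factor. It is characterized by $N\ge0$ on $[0,\infty)$. The \emph{Weyl function} is its ratio $s=\varphi_1/\varphi_2$ at $x=0$, and $|s|<1$. By this characterization, Weyl functions converge when the potentials converge locally uniformly. We also use the uniqueness theorem \cite[Theorem 4.4]{S1}: \emph{a potential in $L^2_{loc}[0,\infty)$ is determined by its Weyl function.}

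If we take a solution of the first system at $t=0$ and solve the second for each $x\ge0$, we obtain a solution of the first system at all times. To see this at our regularity, mollify $q$ in $t$. The compatibility condition then holds up to an error that tends to zero locally uniformly, and Lemma \ref{cauchy} allows us to pass to the limit. The same lemma gives $|\Phi(x,t)|\le C(k,t)|\Phi(x,0)|$, so square-integrable solutions remain square-integrable.

From now on $\Phi$ is evaluated at $x=0$. The second system gives
\begin{equation}\label{ric}
s_t=-i(2k^2+|f|^2)s+B-B^*s^2,\qquad B=kf+\tfrac i2h,\quad B^*=k\bar f-\tfrac i2\bar h,
\end{equation}
and $\bigl|N_t+2\Im(k^2)|\Phi|^2\bigr|\le2|f||\Im k||\Phi|^2$. In particular,
\begin{equation}\label{Nt}
N_t\ge|\Im k^2|\,|\Phi|^2\qquad\text{if }\Im k^2\le0\text{ and }|\Re k|\ge|f| .
\end{equation}

\subsection{Continuation across the spectrum}
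For a small angle $\beta>0$ define
\begin{align*}
\Sigma&=\{z\ne0:\ -\tfrac\pi2+\beta\le\arg z\le\tfrac\pi2+2\beta\},& O&=\{z\in\Sigma:\ \arg z\le-\tfrac\pi2+2\beta\},\\
\Sigma'&=\{z\ne0:\ -\tfrac\pi2+\tfrac\beta2\le\arg z\le\tfrac\pi2+3\beta\},& O'&=\{z\in\Sigma':\ \arg z\le-\tfrac\pi2+3\beta\}.
\end{align*}
Let $D$ and $D'$ be the parts of $\Sigma$ and $\Sigma'$ where $|z|\ge1$. We call the part where $|z|=1$ \emph{the arc}. Note that $-O\subset\Sigma$ and $-O'\subset\Sigma'$.

Each of the two edges of $O$ lies on a line that bounds a half-plane contained in $\Sigma$. We will use the following \emph{covering property}. Every $z\in\Sigma$ either lies in one of these two half-planes at an angle at least $\beta/2$ from its boundary, or belongs to $O\cup(-O)$ and $-z$ lies in such a position. The same holds for $\Sigma'$ and $O'$.

We require $b\sin3\beta<|a|/2$. On $\Sigma'$ we can then define, with principal branches, the holomorphic functions
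\[
k=\frac b2\Bigl(z+\frac1z\Bigr),\qquad \xi=\sqrt{\frac b2}\,\frac{z-1}{\sqrt z}\sqrt{k-a},\qquad \zeta=k+\frac\nu2+\xi .
\]
We have $\xi^2=(k-a)(k-b)$ and $\zeta+\zeta^{-1}=2k+\nu$. Moreover $|\zeta|=1$ on the arc, $|\zeta|>1$ for $|z|>1$, and $\zeta(1/z)=1/\zeta(z)$ when $1/z\in\Sigma'$.

Let $\Phi(z,0)$ be the value at $x=0$ of the solution of the first system in \eqref{lax} at $t=0$ that equals $(-iq(R,0)/\zeta,\,1)^T$ at $x=R$. For this solution $\varphi_1/\varphi_2=-iq(x,0)/\zeta$ on all of $[R,\infty)$. Let $\Phi(z,t)$ evolve by the second system at $x=0$. It is holomorphic in $z$ and never zero, and $s(z,t)=\varphi_1/\varphi_2$ solves \eqref{ric}.

Both systems are traceless, they conserve $N$ for real $k$, and the map $(\varphi_1,\varphi_2)\mapsto(\bar\varphi_2,\bar\varphi_1)$ takes solutions for $k$ to solutions for $\bar k$. This gives the following properties for $z\in\Sigma'$ and $t\ge0$.
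\begin{enumerate}
\item[(P1)] If $|z|>1$ and $\Im z\ge0$, then $N(z,t)>0$. If also $\Im z>0$, then $s(z,t)$ is the Weyl function of $q(\cdot,t)$ at $k$.
\item[(P2)] $|s|=1$ on the arc, and $s(1/\bar z,t)=1/\overline{s(z,t)}$.
\item[(P3)] If $|z|\ge1$ and $\Im z<0$, then $|\det(\Phi(z,t),\Phi(1/z,t))|=|\zeta-\zeta^{-1}|\ne0$. If also $|z|>1$, then $N(1/z,t)<0$.
\end{enumerate}

Let $\alpha(\phi,t)$ be a continuous argument of $s(e^{i\phi},t)$. Near $z=i$ the vector $\Phi(z,0)$ is holomorphic and bounded above and below, uniformly in $u_0\in X_R$ and $|v|\le v_0$. We can therefore fix $\beta<\pi/8$, depending only on $R$ and $v_0$, so that
\begin{equation}\label{beta}
\bigl|\alpha(\tfrac\pi2-3\beta,0)-\alpha(\tfrac\pi2+3\beta,0)\bigr|\le\pi .
\end{equation}

Below the real axis $s$ may have poles. The next lemma shows that the evolution removes them.

\begin{lemma}\label{lower}
There is $C_1$ with the following property. If $z\in D'$, $|z|>1$, $\Im z<0$, $t\Re k\ge C_1$ and $\Re k\ge\sup_{[0,t]}|f|$, then $N(z,t)\ge|\Im k|$.
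\end{lemma}
\begin{proof}
Let $y=|\Im k|$, $\lambda=2y\Re k$ and $n=1-|\zeta|^{-2}$. A tilde denotes evaluation at $1/z$, which has the same $k$. By \eqref{Nx} and Gronwall's inequality on $[0,R]$, there is $E=Ce^{2Ry}\ge2$ such that
\[
N(0)\ge n-yE,\qquad|\tilde N(0)|\le|\zeta|^2(n+yE).
\]
If $n\ge2yE$, we conclude by \eqref{Nt}. Assume that $n<2yE$.

We claim that $W:=|\zeta-\zeta^{-1}|\ge|\zeta|/(2E)$. This is clear if $|\zeta|\ge2$. Otherwise $y=\frac12n|\zeta||\sin\arg\zeta|\le n|\sin\arg\zeta|$, so that $W\ge|\zeta||\sin\arg\zeta|\ge|\zeta|/(2E)$.

Since $\tilde N<0$ and $\tilde N_t\ge\lambda|\tilde\Phi|^2\ge\lambda|\tilde N|$, we have
\[
\lambda\int_{t/2}^t|\tilde\Phi|^2\le|\tilde N(t/2)|\le e^{-\lambda t/2}|\tilde N(0)|.
\]
Also $|\Phi||\tilde\Phi|\ge W$ by (P3). By \eqref{Nt} and the Cauchy-Schwarz inequality,
\[
N(t)\ge N(0)+\lambda\int_{t/2}^t|\Phi|^2\ge-yE+\frac{\lambda^2t^2W^2e^{\lambda t/2}}{4|\tilde N(0)|}\ge-yE+\frac{y(t\Re k)^2e^{yt\Re k}}{12E^3}.
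\]
The right side is at least $yE$ if $t\Re k$ is large enough.
\end{proof}

\begin{lemma}\label{infty}
For a fixed solution, $2ik\,s(z,t)\to f(t)$ as $z\to\infty$ in $\Sigma'$, uniformly for $t$ in compact subsets of $(0,\infty)$.
\end{lemma}
\begin{proof}
Here constants depend on the solution and on the time interval. By (P1) and Lemma \ref{lower}, $|s|<1$ for large $|z|$. On the two edges of $\Sigma'$ we have $\Re(-2ik^2)\le-c|k|^2$ for large $|z|$. Since $f$ is bounded and $h\in L^2_{loc}$, Duhamel's formula for \eqref{ric} gives $s=O(1/|k|)$ there. Hence $s_t+2ik^2s=kf+O(1+|h|)$, and Duhamel's formula now gives $s=f/(2ik)+o(1/|k|)$ on the edges. The Phragm\'en-Lindel\"of principle extends this to the sector.
\end{proof}

The reference state is the half black soliton $b\tanh(bx)e^{i\theta}$ with $\theta'=-b^2$. It has $f=0$, $h=b^2e^{i\theta}$ and $s=e^{i\theta}z^{-2}$. Accordingly, we define a continuous phase $\theta$, a remainder $r$ and a jump $J$ by
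\begin{equation}\label{defs}
e^{i\theta(t)}=s(1,t),\qquad s=e^{i\theta}z^{-2}(1+r),\qquad J(z,t)=s(z,t)-s(-z,t).
\end{equation}
We measure them by $\|r\|=\sup_D|r|/|z|$ and $\|J\|=\sup_{O\cap D}|z||J|$.

\section{The transient regime}\label{trans}
\begin{proposition}\label{enter}
For every $m>0$ there are $t_0$ and $g_1$ such that, if $g\ge g_1$, $|v|\le v_0$, $u_0\in X_R$ and $t\in[t_0,t_0+2]$, then $s_\pm(\cdot,t)$ have no poles in $D$ and $\|r_\pm(t)\|\le m$.
\end{proposition}
\begin{proof}
Otherwise, for each $n$ there are counterexamples with $t=t_n\in[n,n+2]$ and arbitrarily large $g$. By Lemma \ref{cauchy}, $\|h\|_{L^1(0,n+2)}\le C(n)$. We take $g$ so large that $\sup_{[0,n+2]}|f|$, multiplied by any of the constants $C(n)$ below, tends to zero. Write $s_n=s(\cdot,t_n)$.

In the lower part of $D'$ we have $\Re k\ge b\sin(\beta/2)$. By Lemma \ref{lower}, there is $t_*$ independent of $n$ such that $|s|<1$ on $D'$ off the arc for $t_*\le t\le n+2$.

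\emph{Step 1: the jump tends to zero.} Let $z\in O'$ with $|z|\ge2$, and let a tilde denote evaluation at $-z$. The determinant $W=\varphi_1\tilde\varphi_2-\varphi_2\tilde\varphi_1$ satisfies $W_t=2k\varphi_2\tilde\varphi_2(f-\bar fs\tilde s)$. Hence
\[
J(t_n)=\frac{W(t_*)}{(\varphi_2\tilde\varphi_2)(t_n)}+2k\int_{t_*}^{t_n}(f-\bar fs\tilde s)(\tau)\frac{(\varphi_2\tilde\varphi_2)(\tau)}{(\varphi_2\tilde\varphi_2)(t_n)}\,d\tau .
\]
We have $|W(t_*)|\le e^{C|z|^2}$. By \eqref{Nt} and Lemma \ref{lower}, $|\varphi_2(t_n)|^2\ge N(t_n)\ge ce^{c|z|^2(t_n-t_*)}$. By \eqref{Nt} and \eqref{Nx}, $|\tilde\varphi_2(t_n)|^2\ge\tilde N(0)\ge c$. Furthermore
\[
\partial_t\log|\varphi_2|=-\Im k^2+\Re(B^*s)\ge c|z|^2-|h|/2,
\]
and the same holds for $\tilde\varphi_2$. So the integral term is at most $C(n)\sup|f|/|z|$. We conclude that
\[
j_n:=\sup_{z\in O',\,|z|\ge2}|z||J(z,t_n)|\to0 .
\]

\emph{Step 2: large $z$.} Apply Cauchy's formula with the kernel $2z'/(z'^2-z^2)$ in the part $|z'|>2$ of one of the two half-planes of the covering property. By Lemma \ref{infty} there is no contribution from infinity. The two rays combine into an integral of $J$, and the semicircle contributes $O(|z|^{-2})$. By the covering property,
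\begin{equation}\label{tail}
|z||s_n(z)|\le Cj_n+C/|z|\qquad(z\in D',\ |z|\ge3).
\end{equation}
Along a subsequence, $s_n\to S$ locally uniformly in the interior of $D'$. By Step 1 and analytic continuation, $S(z)=S(-z)$ on the overlap. Thus $S$ is a holomorphic function of $z^2$ on $|z|>1$. It is bounded by $1$ and vanishes at infinity, so $|S(z)|\le|z|^{-2}$ by the Schwarz lemma.

\emph{Step 3: the winding on the arc.} Since $|s_n|<1$ outside the arc, $\alpha(\phi,t_n)$ decreases in $\phi$. By (P3), the difference $\alpha(-\phi,t_n)-\alpha(\phi,t_n)$ is not in $2\pi\Z$ for $0<\phi\le\frac\pi2-\frac\beta2$. It vanishes at $\phi=0$, so it is less than $2\pi$.

For real $k$,
\begin{equation}\label{prufer}
\alpha_t=-2k^2-|f|^2+2\Im(Be^{-i\alpha}).
\end{equation}
The angles $\frac\pi2\pm3\beta$ correspond to opposite values of $k$, so the two functions $\alpha(\frac\pi2\pm3\beta,\cdot)$ solve the same equation up to $O(|f|)$. If their difference reached $2\pi$ before time $n+2$, Gronwall's inequality would make it $2\pi+o(1)$ at time $0$, contradicting \eqref{beta}. Hence the measures $|\partial_\phi\alpha(\phi,t_n)|\,d\phi$ have mass less than $4\pi$ on the arc of $\Sigma'$. We may assume that they converge weakly to a measure $\varpi$.

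\emph{Step 4: the limit.} Let $p$ be an interior point of the arc with $\varpi(\{p\})<2\pi$. By (P2), $s_n$ takes unimodular values only on the arc. So in a small disc around $p$ it omits an arc of values of fixed length. By Montel's theorem $s_n\to S$ uniformly near $p$, where $S$ now denotes the continuation, and $|S|=1$ on the arc near $p$. The bound $|S|\le|z|^{-2}$ then gives $|S'(p)|\ge2$.

All but at most two interior points are of this kind, and the arc is longer than $\pi$. So these points carry mass greater than $2\pi$, and there is no room for an atom of mass $2\pi$. Thus $S$ is a finite Blaschke product in $z^{-2}$. Its degree is one, because the arc is longer than $\pi$ and has mass at most $4\pi$.

Therefore $s_n\to e^{i\vartheta}z^{-2}$ for some $\vartheta$, uniformly on compact subsets of $D$. With \eqref{tail} this gives $\|r(t_n)\|\to0$, a contradiction.
\end{proof}

\section{The perturbative regime}\label{pert}
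\begin{definition}
A \emph{trajectory of size $m$} on an open interval $I$, with velocity $v\in[-v_0,v_0]$, consists of $f\in C(I)$ and $h_\pm\in L^2_{loc}(I)$ satisfying \eqref{jump}, and of $s_\pm\in C(D\times I)$ with the following properties. They are holomorphic in $z$ in the interior of $D$, are unimodular on the arc, solve \eqref{ric} with $k=b_\pm(z+1/z)/2$, and satisfy $|f|+\|r_+\|+\|r_-\|\le m$.
\end{definition}
For a trajectory we put
\[
F_\pm=e^{-i\theta_\pm}f,\qquad\eta_\pm=e^{-i\theta_\pm}h_\pm-b_\pm^2,\qquad\psi=\theta_+-\theta_- .
\]
Equation \eqref{ric} at $z=1$ reads
\begin{equation}\label{theta}
\theta'=-b^2+\Re\eta+2b\Im F-|F|^2 .
\end{equation}
Given two trajectories with the same $\eps$, we denote the difference of any quantity by $\Delta$, and set
\[
X=\|\Delta r_+\|+\|\Delta r_-\|,\qquad\Theta=|\Delta\theta_+|+|\Delta\theta_-|,\qquad H=|\Delta h_+|+|\Delta h_-| .
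\]
By \eqref{jump}, $|\Delta f|\le\eps H$.

\subsection{The boundary values}
\begin{lemma}\label{dtn}
Consider a trajectory of size $1$ on $(t_0,t_1)$. On $(t_0+1,t_1)$ we have $|h_\pm|\le C$ and $|f|\le C\eps$, and the norms of $h_\pm$ in $C^{1/2}$ and of $f$ in $C^{4/5}$ on unit subintervals are at most $C$. For two such trajectories and $t\in(t_0+2,t_1)$,
\begin{equation}\label{H}
H(t)\lesssim|\Delta v|+\sup_{[t-1,t]}(X+\Theta).
\end{equation}
\end{lemma}
\begin{proof}
Regard $s$ as a function of $k$ in the domain
\[
\Omega=\{|k|>K,\ -\tfrac\pi2+\tfrac{3\beta}2<\arg k<\tfrac\pi2+\tfrac{3\beta}2\}.
\]
For a large fixed $K$, the corresponding $z$ has $|z|\ge2$ and stays at an angle at least $\beta/4$ from the edges of $\Sigma$. Hence $|s|\lesssim1/|k|$. By Cauchy's estimate for $\partial_zs$, the difference at equal $k$ satisfies $|k||\Delta s|\lesssim X+\Theta+|\Delta v|$.

Let $\chi\in C_c^\infty(t_0,t_1)$. By \eqref{ric},
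\[
(\partial_t+2ik^2)(\chi s)=k\chi f+\tfrac i2\chi h+\mathcal N,\qquad\mathcal N=\chi's-i\chi|f|^2s-\chi B^*s^2 .
\]
Take the Laplace transform in $t$, with variable $\lambda$ and $\Re\lambda$ large. Evaluate it at $k_\lambda=e^{i\pi/4}\sqrt{\lambda/2}\in\Omega$, where $\lambda+2ik_\lambda^2=0$. With $\Lambda=(1-i)\sqrt\lambda$ we obtain
\[
\widehat{\chi h}+\Lambda\widehat{\chi f}=2i\widehat{\mathcal N}(k_\lambda,\lambda)=\frac{4i}\pi\int_{\partial\Omega}\frac{k\,\widehat{\mathcal N}(k,\lambda)}{\lambda+2ik^2}\,dk .
\]
The last equality is Cauchy's formula; note that $\widehat{\mathcal N}=O(1/|k|)$ and $-k_\lambda\notin\overline\Omega$. The right side is the transform of
\[
\mathcal R(t)=\frac{4i}\pi\int_{-\infty}^t\int_{\partial\Omega}k\,e^{-2ik^2(t-\tau)}\mathcal N(k,\tau)\,dk\,d\tau .
\]
Together with \eqref{jump}, this gives
\begin{equation}\label{vol}
\chi(h_+-h_-)=\mathcal R_+-\mathcal R_-,\qquad\chi(h_++h_-)=(1+2\eps\Lambda)^{-1}(\mathcal R_++\mathcal R_-).
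\end{equation}
For $\Re p>0$ we have
\[
\frac1{1+p\sqrt\lambda}=\frac1\pi\int_0^\infty\frac{p\sqrt y}{1+p^2y}\,\frac{dy}{\lambda+y}.
\]
With $p=2(1-i)\eps$, this shows that $(1+2\eps\Lambda)^{-1}$ is a causal convolution whose kernel has $L^1$ norm bounded independently of $\eps$.

All these operators are causal, so the way in which $\chi$ is switched off after the time of interest does not matter. We let $\chi$ rise from $0$ to $1$ during the unit of time that precedes the time, or the unit interval, under consideration.

On $\partial\Omega$ we have $|e^{-2ik^2\tau}|\le Ce^{-c|k|^2\tau}$ for $0\le\tau\le2$, and $|\mathcal N|\lesssim|k|^{-1}+|\chi h||k|^{-2}$. The second term produces a logarithmic kernel, which is in $L^2$. So $\mathcal R_\pm$ are bounded, and by \eqref{vol} the function $y(t)=\sup_{\tau\le t}(|\chi h_+|+|\chi h_-|)$ is finite. It satisfies
\[
y(t)\lesssim\int_{t-2}^t(t-\tau)^{-1/2}(1+y(\tau))\,d\tau .
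\]
The singular Gronwall inequality gives $y\le C$, and then $|f|\le C\eps$ by \eqref{jump}.

Now $|\mathcal N|\lesssim1/|k|$, so the formula for $\mathcal R$ bounds it in $C^{1/2}$, and \eqref{vol} bounds $\chi h_\pm$ in $C^{1/2}$. The function $\chi f=\Lambda^{-1}(\mathcal R-\chi h)$ is a half-integral of a $C^{1/2}$ function, so it is bounded in $C^{4/5}$.

Finally, once the $h_\pm$ are bounded, $|k||\Delta\mathcal N|\lesssim\chi H+X+\Theta+|\Delta v|$. The same Gronwall argument proves \eqref{H}.
\end{proof}

\subsection{Damping of the remainder}
We first show that a function on $\Sigma$ is controlled by its jump.

\begin{lemma}\label{cousin}
Let $d$ be continuous on $\Sigma$ and holomorphic inside, with $d(1)=0$ and $d=O(|z|+|z|^{-1})$. Then
\[
\sup_\Sigma\frac{|d(z)|}{|z|+|z|^{-1}}\le C\sup_O\frac{|d(z)-d(-z)|}{|z|+|z|^{-1}} .
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be an edge of $O$, and let $z$ lie in the corresponding half-plane. By the residue theorem,
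\[
d(z)=\frac1{2\pi i}\int_\Gamma\bigl(d(z')-d(-z')\bigr)\frac{2z'(z^2-1)}{(z'^2-z^2)(z'^2-1)}\,dz' .
\]
Suppose that $z$ is at an angle at least $\beta/2$ from $\pm\Gamma$. Then the integral is at most $C$ times the supremum on the right, multiplied by
\[
\int_0^\infty\frac{|z|^2+1}{y^2+|z|^2}\,dy=\frac\pi2\bigl(|z|+|z|^{-1}\bigr).
\]
The covering property completes the proof.
\end{proof}

Subtracting \eqref{ric} at $z$ and at $-z$, and writing $\tilde s=s(-z)$, we get for $z\in O\cap D$
\begin{equation}\label{J}
J_t=AJ+2kf-k\bar f(s^2+\tilde s^2),\qquad A=-i(2k^2+|f|^2)+\tfrac i2\bar h(s+\tilde s).
\end{equation}
Every source term contains $f$, which is $O(\eps)$.

\begin{lemma}\label{damp}
There are $m_0,\gamma>0$ such that the following holds on $(t_0+1,t_1)$, for trajectories of size $m\le m_0$ on $(t_0,t_1)$.
\begin{enumerate}
\item[(i)] $\|J\|\lesssim\|r\|\lesssim\|J\|$ and $\|\Delta r\|\lesssim\|\Delta(e^{-i\theta}J)\|$.
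\item[(ii)] On every interval $I$ of length at most $1$,
\[
\Bigl|\int_I\eta\Bigr|\lesssim m,\qquad\Bigl|\int_I\Delta\eta\Bigr|\lesssim\sup_I\bigl(\|\Delta r\|+|\Delta F|+m|\Delta\eta|+m|\Delta v|\bigr).
\]
\item[(iii)] $\bigl|\exp\int_\tau^tA\bigr|\le2e^{-2\gamma|z|^2(t-\tau)}$ for $\tau\le t$ and $z\in O\cap D$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $e^{-i\theta}z^2J=r(z)-r(-z)$, which gives the first bound. Put
\[
d=\frac{r}{1+r/(1+z)},\qquad\text{that is,}\qquad\frac1d=\frac1r+\frac1{1+z}.
\]
On the arc $|1+r|=1$, so $\Re(1/r)=-\frac12$ where $r\ne0$, while $\Re(1/(1+z))=\frac12$. Hence $d$ is imaginary on the arc, and it extends to $\Sigma$ by $d(1/\bar z)=-\overline{d(z)}$. Also $d(1)=0$.

Since $|r/(1+z)|\lesssim m$ on $D$, we have $\Delta d=(1+O(m))\Delta r$ there. By Lemma \ref{cousin} and the reflection symmetry,
\[
\|\Delta r\|\lesssim\|\Delta(e^{-i\theta}J)\|+m\|\Delta r\|,
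\]
and the last term can be absorbed. Comparing $r$ with $0$ in the same way gives $\|r\|\lesssim\|J\|$.

(ii) Write \eqref{ric} at $z=2$, where $k=5b/4$, for the function $e^{-i\theta}s=(1+r)/4$, and substitute \eqref{theta}. This gives
\[
\tfrac14\partial_tr(2,t)=\tfrac{9i}{32}\Re\eta-\tfrac{15}{32}\Im\eta+\mathcal P .
\]
Here $\mathcal P$ is a polynomial in $b,r(2,t),F,\bar F,\eta,\bar\eta$, each of whose monomials contains $r(2,t)$, $F$ or $\bar F$. Since $\eta$ is bounded by Lemma \ref{dtn}, both estimates follow by integrating over $I$.

(iii) We have $\frac i2\bar h(s+\tilde s)=i(b^2+\bar\eta)z^{-2}+O(m)$, and therefore
\[
\Re A=\tfrac{b^2}2\bigl(|z|^2+|z|^{-2}\bigr)\sin(2\arg z)+\Re(i\bar\eta z^{-2})+O(m).
\]
On $O$ we have $\sin(2\arg z)\le-\sin2\beta$. By (ii), $\int_\tau^t\Re A\le-c|z|^2(t-\tau)+Cm(1+t-\tau)$, which proves the claim for small $m_0$.
\end{proof}

\begin{proposition}\label{global}
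For large $g$ there is $t_g$ such that every solution with $u_0\in X_R$ and $|v|\le v_0$ defines a trajectory of size $C\eps$ on $(t_g,\infty)$.
\end{proposition}
\begin{proof}
Let $m$ be much smaller than $m_0$. By Proposition \ref{enter} and Lemma \ref{cauchy}, for large $g$ we have a trajectory of size $3m$ on $(t_0,t_0+2)$. Let $(t_0,t_1)$ be the maximal interval on which it has size $m_0$. Lemmas \ref{dtn} and \ref{damp}, with Duhamel's formula for \eqref{J}, give for $t_0+1<t<t_1$
\begin{equation}\label{decay}
|f(t)|+\|r_+(t)\|+\|r_-(t)\|\le Cme^{-2\gamma(t-t_0)}+C\eps\le m_0/2 .
\end{equation}
Suppose that $t_1<\infty$. Since $\Phi$ is continuous and nonzero, \eqref{decay} shows that $\varphi_2(\cdot,t_1)$ has no zeros in $D$. So $r$ is continuous on compact subsets of $D$ for $t$ near $t_1$. For large $z$, Lemma \ref{infty} gives $|r|/|z|\le C|f|+o(1)$, uniformly for $t$ near $t_1$. Thus the trajectory extends beyond $t_1$ with size $m_0$, a contradiction. Hence \eqref{decay} holds for all $t>t_0+1$.
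\end{proof}

\subsection{Comparison of two trajectories}
The next proposition says that the present value of $\psi$ determines the state. The proof uses weighted norms in the past, as in the Lyapunov-Perron method.

\begin{proposition}\label{comp}
Let $g$ be large and $\ell\ge2$. Consider two trajectories of size $C\eps$ on $(-\ell-2,1)$, and set
\[
Z=\operatorname{dist}(\Delta\psi(0),2\pi\Z)+|\Delta v|+e^{-\gamma\ell}.
\]
Then, at time $0$,
\begin{equation}\label{c1}
\|\Delta r_\pm\|+|\Delta\eta_\pm|+\eps^{-1}|\Delta F_\pm|+|\Delta\theta_\pm'|\lesssim Z .
\end{equation}
Moreover,
\begin{equation}\label{c2}
\Delta\psi(0)-\Delta\psi(-1)=2\Delta v+O(\eps Z).
\end{equation}
\end{proposition}
\begin{proof}
After multiplying one trajectory by a constant phase and changing $\theta_-$ by a multiple of $2\pi$, we may assume that $\Theta(0)\le Z$. For a function $y$ of time, write $y_*=\sup_{-\ell\le t\le0}e^{\gamma t}|y(t)|$. Put
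\[
\mathcal Z=X_*+\Theta_*+|\Delta v|+e^{-\gamma\ell}.
\]
Lemma \ref{dtn} gives $H_*\lesssim\mathcal Z$. Hence $(\Delta\eta)_*\lesssim\mathcal Z$ and $(\Delta f)_*+(\Delta F)_*\lesssim\eps\mathcal Z$.

Subtract the two equations \eqref{J} at the same $z$. We have $|\Delta A|\lesssim|z|^2|\Delta v|+H+X+\Theta$, and $|J|\lesssim\eps/|z|$ for both trajectories. Thus, with $A$ taken from the first trajectory,
\[
|\partial_t\Delta J-A\,\Delta J|\lesssim\eps|z|\mathcal Ze^{-\gamma t}.
\]
Lemma \ref{damp}(iii) and Duhamel's formula from time $-\ell$ give $\|\Delta J(t)\|\lesssim\eps\mathcal Ze^{-\gamma t}$. By Lemma \ref{damp}(i), $X_*\lesssim\eps\mathcal Z$.

Now \eqref{theta} and Lemma \ref{damp}(ii) give, for $-\ell\le\tau\le t\le\min(0,\tau+1)$,
\begin{equation}\label{inc}
\Delta\theta_\pm(t)-\Delta\theta_\pm(\tau)=-\Delta(b_\pm^2)(t-\tau)+O(\eps\mathcal Ze^{-\gamma\tau}).
\end{equation}
Summing backwards from time $0$, we get $\Theta_*\lesssim\Theta(0)+|\Delta v|+\eps\mathcal Z$. Altogether $\mathcal Z\lesssim Z+\eps\mathcal Z$, so $\mathcal Z\lesssim Z$ for small $\eps$. This proves \eqref{c1}. Since $b_-^2-b_+^2=2v$, \eqref{inc} gives \eqref{c2}.
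\end{proof}

\section{The stationary flows}\label{stat}
\begin{lemma}\label{stationary}
For large $g$ there is a smooth $2\pi$-periodic function $v_*$ such that
\[
\|v_*-\eps\sin\|_{C^2}\lesssim\eps^2,\qquad\max v_*=v_c(g).
\]
For each $\psi\in\R$ there is a stationary flow with velocity $v_*(\psi)$ whose Weyl functions continue to a trajectory of size $C\eps$ on $\R$. This trajectory has $\theta_+-\theta_-=\psi$, $\theta_\pm'=-\mu$ and $\eta_\pm=O(\eps)$.
\end{lemma}
\begin{proof}
A stationary flow corresponds to $q=e^{-i\mu t}Q(x)$. In this proof $f$ and $h_\pm$ are the boundary values of $Q$. Away from the origin there are two first integrals, whose values are found at infinity:
\begin{equation}\label{first}
\Im(\bar QQ')=v,\qquad|Q'|^2-(|Q|^2-\mu)^2=v^2-v^4/4 .
\end{equation}
Hence $|h_+|=|h_-|$. Up to a constant phase, $h_\pm=\varrho e^{\pm i\phi/2}$. Then \eqref{jump} and \eqref{first} become
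\begin{equation}\label{alg}
f=2\eps\varrho\cos(\phi/2),\qquad v=\eps\varrho^2\sin\phi,\qquad\varrho^2=f^4-2\mu f^2+1+2v^2 .
\end{equation}
Since $|f|\le1$ and $|v|<1$, we have $\varrho\le2$. By the implicit function theorem, for small $\eps$ the system \eqref{alg} has exactly one such solution for each $\phi$. It satisfies $\varrho=1+O(\eps^2)$, and $\varrho$ and $v$ are smooth and $2\pi$-periodic in $\phi$.

Conversely, solve the stationary equation on each half-line with these data. By \eqref{first}, $\rho=|Q|^2$ satisfies $\rho'^2=4(\rho-v^2)(1-\rho)^2$ with $\rho(0)<1$. So $Q$ consists of two pieces of a dark soliton and is a stationary flow. Therefore $\max_\phi v=v_c(g)$.

The Weyl function has the form $e^{-i\mu t}\sigma$. By \eqref{ric}, $B^*\sigma^2+2iP\sigma-B=0$, where $P=k^2+(|f|^2-\mu)/2$. By \eqref{first},
\begin{equation}\label{disc}
P^2-BB^*=(k-\nu/2)^2(k-a)(k-b).
\end{equation}
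The root that is bounded for large $k$ is
\[
\sigma=\frac{B}{i\bigl(P+(k-\nu/2)\xi\bigr)} .
\]
Since $f,\nu=O(\eps)$, on $D$ we have $P+(k-\nu/2)\xi=\frac12z^2(1+O(\eps))$ and $B=\frac i2(h+O(\eps|z|))$. Thus $\sigma$ is holomorphic on $D$ and $\|r\|\lesssim\eps$. On the arc $P$ is real and $\xi$ is imaginary, so $|\sigma|=1$ by \eqref{disc}.

At $z=1$ we find $\theta_\pm=\arg(h_\pm-2ib_\pm f)-\mu t$. Hence $\eta_\pm=O(\eps)$, and $\psi-\phi$ is $2\pi$-periodic and $O(\eps)$ in $C^2$. We take $\psi$ as the parameter in place of $\phi$.
\end{proof}

\section{The dynamics of the relative phase}\label{phase}
By the symmetry $x\mapsto-x$ we may assume that $v\ge0$. We fix a large $g$ and a solution with $u_0\in X_R$, and put
\[
w(\psi)=v-v_*(\psi),\qquad\text{so that }|w'|\le2\eps .
\]
From now on the constants in $O(e^{-\gamma t})$ may depend on $g$, $v$ and $u_0$. At time $t$, apply Proposition \ref{comp} to the solution and to the stationary flow with relative phase $\psi(t)$. This gives
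\begin{align}
\psi(t)-\psi(t-1)&=(2+O(\eps))\,w(\psi(t))+O(e^{-\gamma t}),\label{step}\\
|\psi'(t)|&\le C|w(\psi(t))|+O(e^{-\gamma t}).\label{speed}
\end{align}

\subsection{Subcritical velocities}\label{sub}
Let $v\le v_c$. Then $w$ has one or two zeros in each period. If $\psi_0$ is a zero, \eqref{speed} gives $|\psi'|\le C\eps|\psi-\psi_0|+O(e^{-\gamma t})$, and $C\eps<\gamma$. By Gronwall's inequality, if $|\psi-\psi_0|\ge1$ at a sufficiently late time, then $\psi$ never reaches $\psi_0$ afterwards. There are such zeros on both sides, so $\psi$ is bounded.

Let $\mathcal W$ be a primitive of $w$. By \eqref{step} and Taylor's formula, for integers $n$,
\[
\mathcal W(\psi(n))-\mathcal W(\psi(n-1))\ge w(\psi(n))^2-O(e^{-\gamma n}).
\]
Hence $w(\psi(n))\to0$ and $\psi(n)-\psi(n-1)\to0$. The zeros of $w$ are isolated, so $\psi(n)$ converges to a zero $\psi_\infty$. By \eqref{speed}, $\psi(t)\to\psi_\infty$.

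The stationary flow with phase $\psi_\infty$ has velocity $v$. By \eqref{c1}, for each $\tau$ the functions $e^{-i\theta_+(t)}s_\pm(\cdot,t+\tau)$ converge on $D$, as $t\to\infty$, to its Weyl functions at time $\tau$, normalized by $\theta_+(0)=0$.

\subsection{Supercritical velocities}\label{super}
Let $v>v_c$. Then $w\ge v-v_c>0$, and $\psi(t)\to+\infty$ by \eqref{step}. Every value modulo $2\pi$ is therefore attained at arbitrarily late times.

Let $Y=(r_\pm,\eta_\pm,\theta_\pm')$. By \eqref{c1}, if $t'>t$ and $\psi(t')\equiv\psi(t)$ modulo $2\pi$, then $Y(t')-Y(t)=O(e^{-\gamma t})$. So there is a $2\pi$-periodic function $Y^\infty=(r^\infty_\pm,\eta^\infty_\pm,G_\pm)$ such that
\[
Y(t)=Y^\infty(\psi(t))+O(e^{-\gamma t}).
\]
Again by \eqref{c1}, $Y^\infty$ is Lipschitz with constant $C$, and it does not depend on $u_0$. With $G=G_+-G_-$, we obtain
\[
\psi'=G(\psi)+O(e^{-\gamma t}).
\]

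Suppose that $G(\psi_0)=0$, and choose $t_n\to\infty$ with $\psi(t_n)\equiv\psi_0$. Gronwall's inequality gives $\psi(t_n)-\psi(t_n-1)\to0$, contradicting \eqref{step}. So $G$ has no zeros, and $G>0$ because $\psi\to+\infty$. Define
\[
\Psi'=G(\Psi),\quad\Psi(0)=0,\qquad T=\int_0^{2\pi}\frac{d\psi}{G(\psi)},\qquad\vartheta_+(t)=\int_0^tG_+(\Psi),\qquad\vartheta_-=\vartheta_+-\Psi .
\]
The derivative of $\Psi^{-1}(\psi(t))$ is $1+O(e^{-\gamma t})$. Hence $\psi(t)=\Psi(t+\tau_0)+O(e^{-\gamma t})$ for some $\tau_0$, and then $\theta_\pm(t)=\vartheta_\pm(t+\tau_0)+\alpha_0+O(e^{-\gamma t})$ for some $\alpha_0$. Put
\[
s_\pm^\infty=e^{i\vartheta_\pm}z^{-2}\bigl(1+r_\pm^\infty(\Psi)\bigr),\qquad h_\pm^\infty=e^{i\vartheta_\pm}\bigl(b_\pm^2+\eta_\pm^\infty(\Psi)\bigr),\qquad f^\infty=\eps(h_+^\infty+h_-^\infty).
\]
These functions do not depend on $u_0$, and the shift $t\mapsto t+T$ multiplies each of them by $e^{i\vartheta_+(T)}$. We have proved that
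\begin{equation}\label{limit}
(s_\pm,h_\pm,f)(t)=e^{i\alpha_0}(s_\pm^\infty,h_\pm^\infty,f^\infty)(t+\tau_0)+O(e^{-\gamma t}).
\end{equation}

The function $\eta_\pm^\infty(\Psi(t))$ is Lipschitz in $t$ with constant $C$. By Lemma \ref{damp}(ii), its integral over any interval of length $\eps^{1/2}$ is $O(\eps)$. Therefore
\begin{equation}\label{eta}
\eta_\pm^\infty=O(\eps^{1/2}),\qquad|f^\infty|=\eps\,|b_+^2e^{i\Psi}+b_-^2|+O(\eps^{3/2}).
\end{equation}

\subsection{The period}\label{period}
Passing to the limit in \eqref{step}, we get
\begin{equation}\label{Step}
\Psi(t)-\Psi(t-1)=(2+O(\eps))\,w(\Psi(t)).
\end{equation}
Since $|w'|\le2\eps$, it follows that $w=(1+O(\eps))w(\Psi(t))$ on the interval $[\Psi(t-1),\Psi(t)]$. So the integral of $1/(2w)$ over this interval is $1+O(\eps)$. Summing over many unit time steps gives
\[
T=(1+O(\eps))\int_0^{2\pi}\frac{d\psi}{2w(\psi)} .
\]
Let $v_*$ attain its maximum at $\psi_0=\frac\pi2+O(\eps)$. The function $v_*(\psi)-v_c\cos(\psi-\psi_0)$ is $O(\eps^2)$ in $C^2$ and has a double zero at $\psi_0$. It is therefore $O(\eps)\,v_c(1-\cos(\psi-\psi_0))$, and
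\[
w(\psi)=(1+O(\eps))\bigl(v-v_c\cos(\psi-\psi_0)\bigr).
\]
This yields $T=(1+O(\eps))\,\pi/\sqrt{v^2-v_c^2}$.

\section{Convergence away from the impurity}
\begin{lemma}\label{compact}
For every $L>0$, the functions $q(\cdot,t+\cdot)$ with $t$ large are bounded in $L^2(-1,1;H^1(-L,L))$. They are also uniformly bounded and equicontinuous on $[-L,L]\times[-1,1]$.
\end{lemma}
\begin{proof}
We work on one half-line, and constants may depend on $L$. Let $\rho=|q|^2$, $j=\Im(\bar qq_x)$ and $\Pi=|q_x|^2+\frac12\rho^2-\frac14\rho_{xx}$. Then
\[
\rho_t+j_x=0,\qquad j_t+\Pi_x=0,\qquad\Pi|_{x=0}=\tfrac12|h|^2-\tfrac12|f|^4-\Im(\bar ff_t).
\]
Let $\chi(x)=(L-x)_+^8$, and let $\phi(t)$ be a translate of the fourth power of a fixed smooth cutoff. Integration by parts, justified by mollification in $t$, gives
\[
\iint\phi\chi''\bigl(|q_x|^2+\tfrac12\rho^2\bigr)=\iint\bigl(\phi''\chi+\tfrac14\phi\chi''''\bigr)\rho+\mathcal B .
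\]
The boundary term $\mathcal B$ consists of integrals of polynomials in $f,h$ and their conjugates, and a multiple of $\int\phi\Im(\bar ff_t)$. By Lemma \ref{dtn}, $f$ and $h$ are bounded in $H^{3/4}$ and $H^{1/4}$ on unit intervals, so $|\mathcal B|\le C$.

The function $(\phi''\chi+\frac14\phi\chi'''')^2/(\phi\chi'')$ is bounded. By Young's inequality the left side is therefore bounded. As $L$ is arbitrary, this gives the bound in $L^2_tH^1_x$. The equation for $\rho$ then gives a local bound in $L^\infty_tL^2_x$, and interpolation gives one in $L^6_{t,x}$.

The function $y=\phi q$ solves $y_{xx}+2iy_t=\mathcal G$, where $\mathcal G=2\phi|q|^2q+2i\phi'q$. Its Fourier transform in $t$ solves $\hat y_{xx}-2\tau\hat y=\hat{\mathcal G}$. For $\tau\le1$ we solve this equation from the Cauchy data at $x=0$. For $\tau>1$ we solve the Dirichlet problem on $(0,L)$. For $0\le x\le L/2$ we obtain
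\[
|\hat y(x,\tau)|\lesssim|\hat y(0,\tau)|+\langle\tau\rangle^{-1/2}\bigl(|\hat y_x(0,\tau)|+\|\hat{\mathcal G}(\cdot,\tau)\|_{L^2(0,L)}\bigr)+\langle\tau\rangle^{-1}\|\hat y(\cdot,\tau)\|_{H^1(0,L)} .
\]
Since $\mathcal G$ is bounded in $L^2_{t,x}$, the function $q$ is locally bounded in $L^\infty_xH^{1/2}_t$. A product of three functions in $H^{1/2}(\R)$ lies in $H^{1/4}(\R)$. So the same inequality now bounds $q$ locally in $L^\infty_xH^{3/4}_t\subset L^\infty_xC^{1/4}_t$. Finally, averaging over a time interval of length $\sigma$ gives
\[
|q(x,t)-q(x',t)|\lesssim\sigma^{1/4}+\sigma^{-1/2}|x-x'|^{1/2},
\]
which proves equicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t_n\to\infty$ and $\alpha_n\in\R$. By Lemma \ref{compact}, a subsequence of $e^{-i\alpha_n}q(\cdot,t_n+\cdot)$ converges locally uniformly on $\R^2$. The limit $Q$ is a continuous distributional solution of \eqref{NLS} with $Q_x\in L^2_{loc}$. At each time, its two Weyl functions are the limits of those of the sequence. By the uniqueness theorem, their values for $z\in D$ with $\Im z>0$ and $|z|>1$ determine $Q$.

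If $v\le v_c$, take any $t_n\to\infty$ and $\alpha_n=\theta_+(t_n)$. By Section \ref{sub}, every limit is the same stationary flow. This proves (a).

If $v>v_c$, take $t_n=nT-\tau_0$ and $\alpha_n=\alpha_0+n\vartheta_+(T)$. By \eqref{limit}, every limit has the Weyl functions $s_\pm^\infty$. Thus the whole sequence converges, $Q$ does not depend on $u_0$, and $Q(x,t+T)=e^{i\vartheta_+(T)}Q(x,t)$. It follows that $q(\cdot,t)-e^{i\alpha_0}Q(\cdot,t+\tau_0)\to0$ locally uniformly.

On each half-line, the identity
\[
q(x)=f+xh+\int_0^x(x-x')\bigl(2|q|^2q-2iq_t\bigr)dx'
\]
passes to the limit in distributions in $t$. So $f^\infty$ and $h_\pm^\infty$ are the boundary values of $Q$, and \eqref{limit} gives the exponential rate. We set $U=e^{ivx-i\mu t}\bar Q$.

Suppose that a time shift by $T'>0$ multiplies $U$ by a constant. Then it multiplies $s^\infty_+$ and $s^\infty_-$ by one and the same constant. Evaluating at $z=1$ gives $\Psi(T')\in2\pi\Z$, so $T'\in T\Z$.

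Averaging $j_t+\Pi_x=0$ for $Q$ over a period shows that the time average of $\Pi$ is constant on each half-line. Testing this against translates of $(4-x^2)_+^4$ and using Young's inequality as above gives the bound in (b), uniformly in $y$.

Part (c) follows from Section \ref{period} and \eqref{eta}.
\end{proof}

\section{Emission of gray solitons}\label{emis}
\begin{proof}[Proof of Theorem \ref{sol}]
We work on the right half-line. For $k\in[a,b]$, define $\Phi(k,t)$ as in Section \ref{spec}, with $\zeta=k+\frac v2+i\sqrt{(k-a)(b-k)}$. Then $|s|=1$. Write $s=e^{i\alpha(k,t)}$, with $\alpha$ continuous and $\alpha(b,t)=\theta(t)$.

For $a<k<b$ the corresponding solution of the first system in \eqref{lax} decays exponentially at $t=0$, so it is in $L^2(0,\infty)$ at all times. Hence $k$ is an eigenvalue of $L(t)$ whenever $\alpha(k,t)\in2\pi\Z$. The number of eigenvalues is therefore at least $(\theta(t)-\alpha(a,t))/2\pi-1$.

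By \eqref{prufer} and \eqref{theta}, and since $a^2-b^2=2v$,
\[
\theta'-\alpha_t(a,t)\ge\theta'+2a^2+|f|^2-2|af+\tfrac i2h|=4v+\mathcal E(v,F,\eta),
\]
where
\[
\mathcal E=b^2+\Re\eta+2b\Im F-|b^2+\eta-2iaF| .
\]
For a stationary flow the middle expression equals $2P-2|B|$ at $k=a$. This is zero by \eqref{disc}, because $P>0$ there.

The function $\mathcal E$ is smooth for small $F$ and $\eta$, and $\partial_v\mathcal E$ and $\nabla_\eta\mathcal E$ vanish at $F=\eta=0$. Compare the solution with the stationary flow of phase $\psi(t)$. By \eqref{eta} and Lemma \ref{stationary}, both have $|F|+|\eta|\lesssim\eps^{1/2}$ for large $t$. So \eqref{c1} gives
\[
\theta'-\alpha_t(a,t)\ge(4-C\eps^{1/2})\,w(\psi(t))-O(e^{-\gamma t}).
\]
Integrating \eqref{Step} over a period gives $\int_0^Tw(\Psi)\,dt=\pi(1+O(\eps))$. The number of eigenvalues is thus at least $(2-C\eps^{1/2})t/T$ minus a constant, which exceeds $t/T$ for large $t$.
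\end{proof}

\appendix
\section{Proof of Lemma \ref{cauchy}}\label{app}
The argument is standard; see \cite{ILR} for the case $v=0$. Let $\mathcal H=-\frac12\partial_x^2+g\delta$, whose form domain is $H^1$. Choose a smooth function $p$, bounded in $C^3$, that vanishes near $0$ and equals $q(\cdot,0)$ for $|x|\ge R$. Writing $q=e^{-i\mu t}(p+y)$, we obtain
\[
iy_t=\mathcal Hy+(1-\mu)y+(|p+y|^2-1)(p+y)+p_1,\qquad p_1=-\tfrac12(v^2p+p'')\in C_c^\infty .
\]
The nonlinearity is locally Lipschitz on $H^1$, so the problem is locally well posed there. The energy
\[
\tfrac12\|y_x\|_2^2+g|y(0)|^2+(1-\mu)\|y\|_2^2+\tfrac12\bigl\||p+y|^2-1\bigr\|_2^2+2\Re\int p_1\bar y
\]
is conserved and is initially bounded by $C$. Moreover,
\[
\Bigl|\frac d{dt}\|y\|_2^2\Bigr|\lesssim\|y\|_2\bigl(1+\bigl\||p+y|^2-1\bigr\|_2\bigr).
\]
Gronwall's inequality gives global existence and $\|(1+\mathcal H)^{1/2}y(t)\|_2\le C(t_1)$ for $|t|\le t_1+1$, uniformly in $g$. This is the first bound of the lemma.

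Let $\chi(t)$ be a smooth cutoff. Then $\chi y$ and $(i\partial_t-\mathcal H)(\chi y)$ are bounded in $L^2_t$ with values in the form domain, uniformly in $g$. The generalized eigenfunctions of $\mathcal H$ are $\sin\xi x$ and $\cos(\xi|x|-\arctan(g/\xi))$, $\xi>0$. They satisfy \eqref{jump}, and their derivatives are bounded by $\xi$.

Let $\tilde y(\xi,\tau)$ be the transform of $\chi y$ in these eigenfunctions and in time. Then $\langle\xi\rangle\langle\tau+\xi^2/2\rangle\tilde y$ is bounded in $L^2$. Since $\sup_\tau\int\langle\tau+\xi^2/2\rangle^{-2}d\xi<\infty$, the Cauchy-Schwarz inequality bounds $\partial_x(\chi y)(x,\cdot)$ in $L^2_t$, uniformly in $x$ and $g$. It also shows that this trace is continuous in $x$ up to $0^\pm$ and satisfies \eqref{jump}. \qed

\begin{thebibliography}{99}
\bibitem{AC} P. Antonelli and M. Caliaro, \emph{Instability of gray solitons in a Gross-Pitaevskii model with a moving impurity}, arXiv:2607.08190.
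\bibitem{ALM} D. Arcoya, S. L\'opez-Mart\'inez and M. Mart\'inez-Teruel, \emph{Critical velocities for the 1D Gross-Pitaevskii equation with a traveling measure potential}, arXiv:2612.21901.
\bibitem{BFS} A. Boutet de Monvel, A. S. Fokas and D. Shepelsky, \emph{Analysis of the global relation for the nonlinear Schr\"odinger equation on the half-line}, Lett. Math. Phys. 65 (2003), 199--212.
\bibitem{F} A. S. Fokas, \emph{A Unified Approach to Boundary Value Problems}, SIAM, 2008.
\bibitem{H} V. Hakim, \emph{Nonlinear Schr\"odinger flow past an obstacle in one dimension}, Phys. Rev. E 55 (1997), 2835--2845.
\bibitem{ILR} I. Ianni, S. Le Coz and J. Royer, \emph{On the Cauchy problem and the black solitons of a singularly perturbed Gross-Pitaevskii equation}, arXiv:1506.03761.
\bibitem{L} J. Lenells, \emph{Admissible boundary values for the defocusing nonlinear Schr\"odinger equation with asymptotically time-periodic data}, arXiv:1407.5046.
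\bibitem{LF} J. Lenells and A. S. Fokas, \emph{The nonlinear Schr\"odinger equation with $t$-periodic data: I. Exact results}, arXiv:1412.0304.
\bibitem{LEGK} A. M. Leszczyszyn, G. A. El, Yu. G. Gladush and A. M. Kamchatnov, \emph{Transcritical flow of a Bose-Einstein condensate through a penetrable barrier}, Phys. Rev. A 79 (2009), 063608.
\bibitem{M} M. Mari\c s, \emph{Stationary solutions to a nonlinear Schr\"odinger equation with potential in one dimension}, Proc. Roy. Soc. Edinburgh Sect. A 133 (2003), 409--437.
\bibitem{P} N. Pavloff, \emph{Breakdown of superfluidity of an atom laser past an obstacle}, Phys. Rev. A 66 (2002), 013610.
\bibitem{PB} C.-T. Pham and M. Brachet, \emph{Dynamical scaling laws in two types of extended Hamiltonian systems at dissipation onset}, Physica D 163 (2002), 129--149.
\bibitem{PCS} F. Piazza, L. A. Collins and A. Smerzi, \emph{Current-phase relation of a Bose-Einstein condensate flowing through a weak link}, arXiv:0912.3209.
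\bibitem{S1} A. Sakhnovich, \emph{Inverse problem for Dirac systems with locally square-summable potentials and rectangular Weyl functions}, J. Spectr. Theory 5 (2015), 547--569; arXiv:1401.3605.
\bibitem{S2} A. Sakhnovich, \emph{Evolution of Weyl functions and initial-boundary value problems}, arXiv:1507.08796.
\bibitem{ZS} V. E. Zakharov and A. B. Shabat, \emph{Interaction between solitons in a stable medium}, Sov. Phys. JETP 37 (1973), 823--828.
\end{thebibliography}
\end{document}
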